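\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\epsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\myre}{\operatorname{Re}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
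\newcommand{\bit}{\itshape\bfseries}

\begin{document}

\title[Buff forms and continuity of Siegel radii]{Buff forms and continuity of Siegel radii in polynomial families}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Buff and Ch\'eritat proved that the Brjuno function plus the logarithm of the conformal radius of the quadratic Siegel disk extends continuously to all real rotation numbers. In higher degrees this sum need not even be bounded. We show that the theorem nevertheless holds in every degree once the sum is regarded as a locally integrable function of the coefficients. As a consequence, the polynomials with a degenerate parabolic fixed point of rotation number $p/q$ equidistribute as $p/q$ tends to any real number $\theta$, and the limit depends continuously on $\theta$. Such convergence was known for cubic polynomials along the convergents of a number of bounded type. The proof uses the rectifying coordinate of a variant of the Buff form to pass from one convergent to the next, together with a quantitative transversality estimate for parabolic points.
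\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Each good rational approximation to its rotation number costs a Siegel disk part of its size. If $\theta$ is very close to $p/q$, a map with multiplier $\e^{2\pi\ii\theta}$ is a perturbation of a parabolic map whose $q$th iterate has the form $z+Az^{q+1}+\cdots$, and one expects a periodic orbit at distance about $|(\theta-p/q)/A|^{1/q}$ from the fixed point to stand in the way of the rotation. For quadratic polynomials $A$ never vanishes. In higher degrees it vanishes on a hypersurface of the parameter space, and there is one such hypersurface for each $p/q$. How are these hypersurfaces distributed, and what do they do to the size of Siegel disks?

To make the question precise, fix $d\geq 2$ and consider the family
$$
P_{\theta,a}(z):=\e^{2\pi\ii\theta}(z+a_2z^2+\cdots+a_dz^d),\qquad \theta\in\RR,\quad a=(a_2,\ldots,a_d)\in\CC^{d-1},
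$$
in which $a^\circ:=(1,0,\ldots,0)$ gives the quadratic polynomial. If $\theta$ belongs to the set $\cB$ of Brjuno numbers, $P_{\theta,a}$ has a Siegel disk centered at $0$, whose conformal radius we denote by $r_\theta(a)$ (with $r_\theta(0)=+\infty$). If $\theta=p/q$ in lowest terms, then
$$
P_{p/q,a}^{\circ q}(z)=z+A_{p/q}(a)\,z^{q+1}+O(z^{q+2}),
$$
where $A_{p/q}$ is a polynomial with $A_{p/q}(a^\circ)\neq0$ (see \cite[\S10]{M}). The parabolic point is {\bit degenerate} when $A_{p/q}(a)=0$.

The quadratic case is well understood. Let $\Phi(\theta):=\sum_{n\geq0}\theta_0\cdots\theta_{n-1}\log(1/\theta_n)$ be the Brjuno function, where $\theta_0$ and $\theta_{n+1}$ are the fractional parts of $\theta$ and $1/\theta_n$. J.-C.~Yoccoz showed that $\Phi(\theta)+\log r_\theta(a^\circ)$ is bounded below on $\cB$ \cite{Y}. X.~Buff and A.~Ch\'eritat showed that it is bounded above \cite{BC1}, and then that it extends to a continuous function $\Upsilon:\RR\to\RR$ \cite{BC2}. They also observed that for $d\geq3$ the corresponding sum for $\e^{2\pi\ii\theta}(z+z^d)$ is unbounded \cite{BC3}, so their theorem has no pointwise analog in higher degrees.

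Ch\'eritat took up the cubic case in \cite{C2}, partly in collaboration with I.~Zidane. He studied the Laplacian $\mu_\theta$ of $-\log r_\theta$ with respect to the parameter. For $\theta$ of bounded type he proved that $\mu_\theta$ is supported on the curve found by S.~Zakeri in \cite{Z}, and that it is the limit distribution of the degenerate parabolic parameters along the convergents of $\theta$. This leaves open the convergence for all other rotation numbers, as well as the stronger conjecture, due to Buff as far as we know, that $\theta\mapsto\mu_\theta$ extends continuously to $\RR$. More recently, the work of Buff, Ch\'eritat and P.~Roesch \cite{BCR} and of D.~Dudko, Y.~Luo and R.~Zhang \cite{DLZ} has shown that polynomial Siegel disks exist only for Brjuno rotation numbers. Their theorem, which we will not use, decides when the radius vanishes. The continuity problem asks for its asymptotic value. In this paper we solve this problem in every degree.

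Our starting point is the framework of C.~L.~Petersen and Zakeri \cite{PZ} for the study of near-parabolic maps. It is built on the meromorphic $1$-form
\begin{equation}\label{buff}
\frac{f'(z)-1}{(f(z)-z)\Log f'(z)}\,dz,
\end{equation}
which was introduced by Buff and first used in \cite{C1}. Its residue at a simple fixed point is the reciprocal of the logarithm of the multiplier, and its primitive, the {\bit rectifying coordinate}, turns $f$ into a near-translation. In \cite{PZ} the denominator $q$ is fixed and the goal is to control invariant curves. We apply a variant of this construction to the $q$th iterate of a map, with estimates that are uniform in $q$, and observe that the rectifying coordinate straightens the map itself along with its iterate.

Here is the outcome. Let $f=P_{\theta,a}$ and $\la=\e^{2\pi\ii\theta}$. A {\bit $\de$-chart} for $f$ is a univalent map $\psi:\DD\to\CC$ with $\psi(0)=0$ such that near $0$
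\begin{equation}\label{chart}
\psi^{-1}\circ f\circ\psi\,(w)=g(w):=\la w\,\e^{u(w)},
\end{equation}
where $u$ is holomorphic in the unit disk $\DD$, $u(0)=0$ and $|u|\leq\de$. We call $|\psi'(0)|$ the {\bit radius} of the chart and set
$$
X(\theta,\de)=X_a(\theta,\de):=\inf\,\{-\log\rho: P_{\theta,a}\text{ has a $\de$-chart of radius }\rho\}.
$$

\begin{thmx}[Crossing a resonance]\label{A}
There is an absolute constant $C$ with the following property. Let $p/q$ be a convergent of an irrational number $\theta$ and let $q'$ be the denominator of the next convergent. Then, for every $a$ and every $0<\de\leq2q^{-3/2}$,
$$
X(\theta,q'^{-2})\leq X(\theta,\de)+\frac{\log^+(\de q')}{q}+Cq^{-1/4}.
$$
\end{thmx}

Estimates of this kind underlie the lower bounds for Siegel disks in \cite{Y} and \cite{BC2}, where they come from renormalization. What we need from Theorem \ref{A} is the summable error together with the explicit dependence on $\de$. The main work of the paper is to show that the loss predicted by Theorem \ref{A} really occurs, after a change of size at most $1/q$ in the parameter $a$. This follows from a lower bound on the gradient of $A_{p/q}$ (Theorem \ref{trans}), which we obtain by making A.~Epstein's contraction argument for quadratic differentials \cite{E} quantitative.

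To state the main result, define
$$
V_\theta(a):=\log\frac{r_\theta(a^\circ)}{r_\theta(a)}\quad(\theta\in\cB)
\qquad\text{and}\qquad
V_{p/q}(a):=\frac1q\log\left|\frac{A_{p/q}(a)}{A_{p/q}(a^\circ)}\right|.
$$

\begin{thmx}[Continuity]\label{B}
For every $d\geq2$ the map $\theta\mapsto V_\theta$ extends from $\cB\cup\QQ$ to a continuous map $\RR\to\Lloc(\CC^{d-1})$ whose values are plurisubharmonic. In particular:
\begin{enumerate}
\item[(i)] The map $\theta\mapsto\Phi(\theta)+\log r_\theta$ extends from $\cB$ to a continuous map $\RR\to\Lloc(\CC^{d-1})$, namely $\theta\mapsto\Upsilon(\theta)-V_\theta$.
\item[(ii)] The positive closed current $dd^cV_\theta$ depends continuously on $\theta\in\RR$, and
$$
\frac1q\,[A_{p/q}=0]\to dd^cV_\theta\qquad\text{as }\ p/q\to\theta.
$$
\end{enumerate}
\end{thmx}

Here $[A=0]=dd^c\log|A|$ is the current of integration on the zero divisor of $A$. Notice that in (ii) the fractions need not be convergents of $\theta$, and $\theta$ is arbitrary. Thus a limit current exists even when there are no Siegel disks with which to define it.

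For comparison with \cite{C2}, let us spell out the cubic case in the normalization used there, in which the critical points are $1$ and $c$:

\begin{corollary}\label{cubic}
Consider the family
$$
z\mapsto\e^{2\pi\ii\theta}z\Big(1-\frac{1+1/c}{2}\,z+\frac{1}{3c}\,z^2\Big),\qquad c\in\CC^*.
$$
There is a weakly continuous family $\{\mu_\theta\}_{\theta\in\RR}$ of positive measures on $\CC^*$ such that $\mu_\theta$ is the Laplacian of $-\log r_\theta$ when $\theta\in\cB$, and $\mu_{p/q}$ is $2\pi/q$ times the sum of the Dirac masses at the degenerate parabolic parameters, counted with multiplicity.
\end{corollary}

The proof also gives a formula for the radius of an individual Siegel disk. Let $\cG\subset\CC^{d-1}$ be the set of $a$ for which $P_{\theta,a}$ has degree $d$ and $d-1$ distinct non-zero finite critical values. This set is independent of $\theta$, and its complement is an algebraic hypersurface.

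\begin{thmx}[Siegel radius from parabolic data]\label{C}
Let $\theta\in\cB$ have convergents $p_k/q_k$. Then, as $k\to\infty$,
$$
\|\nabla A_{p_k/q_k}\|^{-1/q_k}\to r_\theta
$$
uniformly on compact subsets of $\cG$, and $|A_{p_k/q_k}|^{-1/q_k}\to r_\theta$ almost everywhere.
\end{thmx}

In \S\ref{sec:charts} we collect elementary properties of charts. Theorem \ref{A} is proved in \S\ref{sec:buff}, the gradient bound in \S\ref{sec:trans}, and the remaining results in \S\ref{sec:cont}.

\section{Charts and their basic properties}\label{sec:charts}

\noindent
We will use the following notation:
\begin{enumerate}
\item[$\bullet$] $\DD_t:=\{z\in\CC:|z|<t\}$ and $\HH_t:=\{Z\in\CC:\myre Z<-t\}$.
\item[$\bullet$] $p_k/q_k$ ($k\geq0$, $q_0=1$) are the convergents of an irrational number $\theta$.
\item[$\bullet$] $\beta_k:=(\log q_{k+1})/q_k$, $B_k:=\sum_{i<k}\beta_i$ and $B(\theta):=\sum_{i\geq0}\beta_i$. Thus $\theta\in\cB$ if and only if $B(\theta)<+\infty$.
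\item[$\bullet$] $C$ is a positive constant which may change from line to line. It is absolute, unless a compact set $\cK$ of parameters has been fixed, in which case it may depend on $\cK$. It never depends on $\theta$.
\end{enumerate}
Recall that
\begin{equation}\label{cf}
\frac1{2q_{k+1}}\leq|q_k\theta-p_k|\leq\frac1{q_{k+1}}\qquad\text{and}\qquad q_{k+2}\geq2q_k.
\end{equation}
In particular, $\sum_{i\geq k}q_i^{-1/4}\leq Cq_k^{-1/4}$ and $\sum_{i\geq k}q_i^{-1}\leq4/q_k$.

\subsection{Changing the chart}

The quantity $X(\theta,\de)\in[-\infty,+\infty[$ is non-increasing in $\de$. If $\psi$ is a $\de$-chart, the relation $f\circ\psi=\psi\circ g$ holds throughout $|w|<\e^{-\de}$ by analytic continuation. By the Schwarz lemma, $w\mapsto\psi(tw)$ is a $t\de$-chart for $0<t\leq1$. Also, for $a$ in a compact set there is a $c_0\in\,]0,1[$ such that
\begin{equation}\label{linear}
w\mapsto c_0\de w\quad\text{is a $\de$-chart for all $\theta$ and all }0<\de\leq1.
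\end{equation}

\begin{lemma}\label{change}
Let $\chi(w)=w\,\e^{\kappa(w)}$, where $\kappa$ is holomorphic in $\DD_t$, $\kappa(0)=0$ and $|\kappa|\leq\eta$.
\begin{enumerate}
\item[(i)] $\chi$ takes each value in $\DD_{t\e^{-\eta}}$ exactly once, so it has a univalent inverse $\DD_{t\e^{-\eta}}\to\DD_t$.
\item[(ii)] Let $t\leq1$ and let $\psi$ be a chart of radius $\rho$, with $g$ as in \eqref{chart}. Suppose $\chi\circ g=\la\chi\,\e^{u^*}$ near $0$, where $u^*$ is holomorphic in $\DD_t$, $u^*(0)=0$ and $|u^*|\leq\de^*$. Then $f$ has a $\de^*$-chart of radius $\rho t\e^{-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\chi$ has a single simple zero and satisfies $|\chi(w)|\geq\e^{-\eta}|w|$, so (i) follows from Rouch\'e's theorem. The chart in (ii) is $w\mapsto\psi(\chi^{-1}(t\e^{-\eta}w))$.
\end{proof}

\subsection{Changing the rotation number}

\begin{lemma}\label{perturb}
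For all $\theta,\theta'\in\RR$ and $\de,\eta>0$,
$$
X(\theta',\de+\eta)\leq X(\theta,\de)+\frac{4\pi|\theta-\theta'|}{\eta}+\de+\eta.
$$
\end{lemma}

\begin{proof}
We may assume $\tau:=2\pi(\theta'-\theta)\neq0$. Set $s:=2|\tau|/\eta$ and let $\psi$ be a $\de$-chart for $P_{\theta,a}$. The germ $T(w):=\psi^{-1}(\e^{\ii\tau}\psi(w))$ is the time-$\tau$ flow of the vector field $\ii\,(\psi/\psi')\,\partial/\partial w$. Grunsky's inequality for univalent maps \cite{D} states that
$$
\Big|\log\frac{w\psi'(w)}{\psi(w)}\Big|\leq\log\frac{1+|w|}{1-|w|}.
$$
Hence
$$
\Big|\frac{\psi(w)}{w\psi'(w)}-1\Big|\leq\frac{2|w|}{1-|w|}\leq\frac2s\qquad\text{if }|w|\leq\e^{-s}.
$$
A trajectory which starts in $|w|<\e^{-s-\eta}$ therefore stays in $|w|<\e^{-s}$ for time $|\tau|$, and on the former disk $T(w)=\e^{\ii\tau}w\,\e^{\kappa(w)}$ with $\kappa(0)=0$ and $|\kappa|\leq\eta$. Since $P_{\theta',a}=\e^{\ii\tau}P_{\theta,a}$, we have $\psi^{-1}\circ P_{\theta',a}\circ\psi=T\circ g$ near $0$. It follows that $w\mapsto\psi(\e^{-s-\eta-\de}w)$ is a $(\de+\eta)$-chart for $P_{\theta',a}$.
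\end{proof}

\subsection{Parabolic maps}

When $\theta=p/q$, the classical device of averaging over $q$ iterates removes the terms of order less than $q$ from the error $u$.

\begin{lemma}\label{parab}
Let $A=A_{p/q}(a)$, $\de>0$ and $t\geq0$. Then
\begin{enumerate}
\item[(i)] $X(p/q,\de\e^{-qt})\leq X(p/q,\de)+t+2q\de$.
\item[(ii)] $\frac1q\log|A|\leq X(p/q,\de)+\frac1q\log(q\de)+q\de$.
\item[(iii)] If $A\neq0$, then $X(p/q,\de)\leq\frac1q\log(2|A|/\de)$ for all sufficiently small $\de$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a $\de$-chart $\psi$ of radius $\rho$. For $0\leq j\leq q$ and $|w|<\e^{-q\de}$ we can write $g^{\circ j}(w)=\la^jw\,\e^{u_j(w)}$ with $u_j(0)=0$ and $|u_j|\leq j\de$. Set
\begin{equation}\label{average}
\kappa:=\frac1q\sum_{j=0}^{q-1}u_j\qquad\text{and}\qquad\chi(w):=w\,\e^{\kappa(w)}.
\end{equation}
Since $u_j\circ g=u_{j+1}-u_1$, we have
\begin{equation}\label{average2}
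\chi\circ g=\la\chi\,\e^{u_q/q},\qquad\text{where}\quad u_q(w)=A\,\psi'(0)^qw^q+O(w^{q+1}).
\end{equation}
Cauchy's estimate for $u_q$ gives $|A|\rho^q\e^{-q^2\de}\leq q\de$, which is (ii). By Lemma \ref{change} there is a $\de$-chart of radius $\rho\,\e^{-2q\de}$ whose error vanishes to order $q$ at $0$. Rescaling it by $\e^{-t}$ and applying the Schwarz lemma gives (i). If this chart is rescaled to have a small radius $\rho'$, its error is at most $|A|\rho'^q/q+O(\rho'^{q+1})$, which gives (iii).
\end{proof}

\subsection{Charts from escape times}\label{escape}

Fix a compact set $\cK\subset\cG$ and choose $R>1$ such that $|P_{\theta,a}(z)|\geq2|z|$ whenever $a\in\cK$ and $|z|\geq R/2$. For $f=P_{\theta,a}$ and an integer $L\geq0$, let
$$
E_L:=\{z\in\CC:|f^{\circ L}(z)|<R\}
$$
and let $N_L$ be the component of $E_L$ containing $0$. By the maximum principle $N_L$ is simply connected. Moreover, $\overline{N_{L+1}}\subset N_L\subset\DD_R$ and $f(N_{L+1})\subset N_L$. Define $y(L)$ by
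$$
\psi_L'(0)=\e^{-y(L)},
$$
where $\psi_L:\DD\to N_L$ is the Riemann map with $\psi_L(0)=0$ and $\psi_L'(0)>0$. The sequence $y(L)$ is strictly increasing, with $y(0)=-\log R$. If a $\de$-chart $\psi$ of radius $\rho$ has its image in $\DD_R$, then $\psi(\DD_{\e^{-L\de}})\subset N_L$, so
\begin{equation}\label{ychart}
y(L)\leq-\log\rho+L\de.
\end{equation}
The next lemma is an approximate converse.

\begin{lemma}\label{esc}
If $a\in\cK$, $0<\de\leq1$ and $L\geq C$ is a power of $2$, then
$$
X(\theta,\de)\leq y(L)+\frac{C}{L\de}+\de.
$$
\end{lemma}

\begin{proof}
First suppose that $\gamma:=y(l+1)-y(l)\leq1$ for some $l$. We claim that there is a $\de$-chart with image in $\DD_R$ whose radius $\rho$ satisfies
\begin{equation}\label{onestep}
-\log\rho\leq y(l+1)+12\gamma/\de+\de.
\end{equation}
The self-maps $h_0:=\psi_l^{-1}\circ\psi_{l+1}$ and $h_1:=\psi_l^{-1}\circ f\circ\psi_{l+1}$ of $\DD$ fix $0$, with derivatives $\e^{-\gamma}$ and $\la\e^{-\gamma}$. Set $s:=12\gamma/\de$. The Schwarz--Pick lemma applied to $h_j(w)/w$ gives
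$$
\Big|\frac{h_j(w)}{h_j'(0)w}-1\Big|\leq2\sinh\gamma\ \frac{|w|}{1-|w|}\leq\frac{3\gamma}{s}=\frac\de4\qquad\text{if }|w|<\e^{-s}.
$$
On this disk, then, $h_j(w)=h_j'(0)\,w\,\e^{\kappa_j(w)}$ with $\kappa_j(0)=0$ and $|\kappa_j|\leq\de/2$. By Lemma \ref{change}(i), $h_0^{-1}$ maps the disk $|w|<\e^{-\gamma-s-\de/2}$ into $\DD_{\e^{-s}}$, and there
$$
\psi_l^{-1}\circ f\circ\psi_l\,(w)=h_1(h_0^{-1}(w))=\la w\exp\big((\kappa_1-\kappa_0)(h_0^{-1}(w))\big).
$$
Thus $w\mapsto\psi_l(\e^{-\gamma-s-\de/2}w)$ is the required chart.

Next we show that $D(L):=y(2L)-y(L)$ is bounded along the powers of $2$. By \eqref{linear} and \eqref{ychart}, $y(L)\leq\log L+C$. Hence there is a power of two $L_0\geq32$, depending only on $\cK$, such that $D(L)\leq L$ for $L\geq L_0$. For such $L$ choose $l\in[L,2L[$ with $\gamma\leq D(L)/L$ and apply \eqref{onestep} with $D(L)/L$ in place of $\de$. After rescaling by $1/(1+D(L))$ we obtain a $(1/L)$-chart with $-\log\rho\leq y(2L)+13+\log(1+D(L))$. Now \eqref{ychart} at time $4L$ yields
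$$
D(2L)\leq17+\log(1+D(L)).
$$
By induction, $D(L)\leq L_0$ for every power of two $L\geq L_0$.

Finally, if $L\geq2L_0$ is a power of $2$, there is an $l\in[L/2,L[$ with $\gamma\leq2L_0/L\leq1$, and the lemma follows from \eqref{onestep}.
\end{proof}

\section{Buff forms and proof of Theorem \ref{A}}\label{sec:buff}

\subsection{The form and its rectifying coordinate}

Let $p/q$ be a convergent of an irrational number $\theta$ and let $q'$ be the next denominator. Set
\begin{equation}\label{eta}
\ve:=2\pi\ii\,(q\theta-p)\qquad\text{and}\qquad\eta:=\frac1{q^{3/4}q'}.
\end{equation}
By \eqref{cf},
\begin{equation}\label{eta2}
\frac\pi{q'}\leq|\ve|\leq\frac{2\pi}{q'}\qquad\text{and}\qquad\frac{|\theta-p/q|}{\eta}\leq q^{-1/4}.
\end{equation}
For $g$ as in \eqref{chart}, the iterate $g^{\circ q}$ has multiplier $\e^\ve$ at $0$. We will work in a region where it has no other fixed point. There it is convenient to replace the derivative in the Buff form \eqref{buff} of $g^{\circ q}$ by the difference quotient $g^{\circ q}(w)/w$. This gives the form
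$$
\om:=\frac{dw}{w\,\log(g^{\circ q}(w)/w)},
$$
where the logarithm takes the value $\ve$ at $0$. Like the Buff form, $\om$ has residue $1/\ve$ at the fixed point. Its rectifying coordinate $\phi=\int\om$ has monodromy $2\pi\ii/\ve$, so $\chi=\e^{\ve\phi}$ is single-valued. In the language of \cite[\S2]{PZ}, $\chi$ uniformizes the canonical neighborhood of $0$. The following lemma shows that this neighborhood fills almost all of the chart, and that $\chi$ is a much better coordinate for $g$ than $w$.

\begin{lemma}\label{cross}
$X(\theta,q'^{-2})\leq X(\theta,2\eta)+61\,q^{-1/4}$.
\end{lemma}

\begin{proof}
Take a $\de$-chart with $\de=2\eta$ and put $w=\e^Z$. We regard holomorphic functions of $w$ that vanish at $0$ as periodic functions of $Z$, and write $\|\cdot\|_t$ for the supremum on $\HH_t$. If $v$ is such a function, the Schwarz lemma gives $\|v\|_{t+x}\leq\e^{-x}\|v\|_t$ for $x\geq0$. Therefore its primitive vanishing at $-\infty$ satisfies
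\begin{equation}\label{prim}
\Big\|\int_{-\infty}^Zv\,\Big\|_t\leq\|v\|_t.
\end{equation}
The map $g$ lifts to $G(Z)=Z+2\pi\ii\theta+u(Z)$ with $\|u\|_0\leq\de$. Set $s:=20\,q^{-1/4}$ and $\ell:=|\ve|+q\de$. By \eqref{eta2} and Cauchy's estimates,
$$
q\de\leq q^{1/4}|\ve|,\qquad\ell\leq9\,q^{-3/4}\leq s,\qquad\|u'\|_s\leq\frac\de s,\qquad\|u''\|_s\leq\frac{2\de}{s^2}.
$$
The first $q+1$ iterates of $G$ are defined on $\HH_{2s}$, and $|G^{\circ j}(Z)-Z-2\pi\ii jp/q|\leq\ell$ for $0\leq j\leq q$. Write
$$
F:=G^{\circ q}-2\pi\ii p,\qquad\De(Z):=F(Z)-Z=\ve+v(Z),\qquad v=\sum_{j=0}^{q-1}u\circ G^{\circ j}.
$$
In this coordinate $\om=dZ/\De$.

Let us first check that $\om$ is almost constant. The sum $v_0(Z):=\sum_{j=0}^{q-1}u(Z+2\pi\ii jp/q)$ is a function of $w^q$ which vanishes at $0$ and is bounded by $q\de$. Hence $\|v_0\|_{2s}\leq q\de\,\e^{-2qs}$. Since $\|v-v_0\|_{2s}\leq q\ell\,\|u'\|_s$, we obtain
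\begin{equation}\label{vsmall}
\|v/\ve\|_{2s}\leq q^{1/4}\Big(\frac1{2qs}+\frac\ell s\Big)\leq\frac{10\,q^{-1/2}}{s}=\tfrac12\,q^{-1/4}.
\end{equation}
Thus $\om$ has no pole in $\HH_{2s}$, and $\|\ve/\De-1\|_{2s}\leq q^{-1/4}$. By \eqref{prim} we can normalize the rectifying coordinate so that
$$
\ve\,\phi(Z)=Z+\kappa(Z),\qquad\|\kappa\|_{2s}\leq q^{-1/4},
$$
where $\kappa$ is periodic and vanishes at $-\infty$.

Next we check that $\om$ is almost invariant under $G$. Since $F$ and $G$ commute, $\De(G(Z))=G(Z+\De(Z))-G(Z)$. By Taylor's formula,
$$
|\De\circ G-G'\De|\leq\frac{\de}{s^2}\,|\De|^2\qquad\text{in }\HH_{3s}.
$$
As $G(\HH_{3s})\subset\HH_{2s}$, the bound \eqref{vsmall} gives $|\De|\leq3\,|\De\circ G|$ in $\HH_{3s}$. It follows that in this half-plane
$$
|(\phi\circ G-\phi)'|=\Big|\frac{G'}{\De\circ G}-\frac1\De\Big|\leq\frac{3\de}{s^2}.
$$
The function $u^*:=\ve\,(\phi\circ G-\phi)-2\pi\ii\theta=u+\kappa\circ G-\kappa$ is periodic and vanishes at $-\infty$. By \eqref{prim},
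$$
\|u^*\|_{3s}\leq\frac{3|\ve|\de}{s^2}\leq\frac{12\pi}{400\,q'^2}<q'^{-2}.
$$
Now $\chi=\e^{\ve\phi}=w\,\e^\kappa$ satisfies $\chi\circ g=\la\chi\,\e^{u^*}$. Lemma \ref{change} produces a $q'^{-2}$-chart at the cost of the factor $\exp(-3s-q^{-1/4})$ in the radius.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We pass from $\theta$ to $p/q$, reduce the error there, and come back. Define $t$ by $\e^{qt}=1+\de/\eta$, so that $qt\leq\log^+(\de q')+\log(2q)$. Note that $q(\de+\eta)\leq3q^{-1/2}$. Lemmas \ref{perturb} and \ref{parab}(i), together with \eqref{eta2}, give
\begin{align*}
X(p/q,\de+\eta)&\leq X(\theta,\de)+Cq^{-1/4},\\
X(p/q,\eta)&\leq X(p/q,\de+\eta)+t+6q^{-1/2},\\
X(\theta,2\eta)&\leq X(p/q,\eta)+Cq^{-1/4}.
\end{align*}
The theorem follows by combining these with Lemma \ref{cross}.
\end{proof}

\subsection{The Siegel radius as a limit}

For $\theta\in\cB$ set
$$
x_k(a)=x_k(\theta,a):=X_a(\theta,q_k^{-2})\qquad\text{and}\qquad U_\theta(a):=-\log r_\theta(a)-B(\theta).
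$$
By Theorem \ref{A},
\begin{equation}\label{step}
x_k\leq x_{k+1}\leq x_k+\beta_k+Cq_k^{-1/4}.
\end{equation}

\begin{lemma}\label{limit}
For $\theta\in\cB$ and $k\geq0$,
\begin{equation}\label{sandwich}
x_k-B(\theta)\leq U_\theta\leq x_k-B_k+Cq_k^{-1/4}.
\end{equation}
The functions $U_\theta$ are plurisubharmonic in $\CC^{d-1}$, continuous away from $0$, and locally bounded above uniformly in $\theta$.
\end{lemma}

The last assertion is well known (compare \cite{BP}, \cite{C2} and \cite{Y}), but it takes only a few lines to recover it here.

\begin{proof}
The linearizing parametrization of the Siegel disk is a chart with no error, so $x_k\leq-\log r_\theta$. Conversely, if $x_k<x$ for all $k$, there are $q_k^{-2}$-charts of radius exactly $\e^{-x}$. They form a normal family, and any limit is a univalent map of $\DD$ which conjugates the rotation to $P_{\theta,a}$. Hence $r_\theta\geq\e^{-x}$. Thus $x_k\to-\log r_\theta$, and \eqref{sandwich} follows by summing \eqref{step}. Taking $k=0$ and using \eqref{linear} gives the uniform upper bound.

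If $\psi$ linearizes $P_{\theta,a}$ and $t<1$, then $w\mapsto\psi(tw)$ is a $q_k^{-2}$-chart for all parameters close enough to $a$. Hence $\limsup_{a'\to a}x_k(a')\leq-\log r_\theta(a)$ for every $k$, and by \eqref{sandwich} $U_\theta$ is upper semicontinuous. On the other hand, the linearizing series $w+\sum b_n(a)w^n$ has polynomial coefficients and radius of convergence $r_\theta(a)$, and its sum is univalent. By de Branges's theorem,
$$
-\log r_\theta=\sup_{n\geq2}\ \frac1{n-1}\log\frac{|b_n|}{n}.
$$
This proves lower semicontinuity and the sub-mean value inequality.
\end{proof}

In the opposite direction to \eqref{step}, a large coefficient $A_{p_k/q_k}$ forces the next chart to be small:

\begin{lemma}\label{loss}
For $\theta\in\cB$, $k\geq0$ and every $a$,
$$
\frac1{q_k}\log|A_{p_k/q_k}(a)|+\beta_k\leq x_{k+1}(a)+Cq_k^{-1/4}.
$$
\end{lemma}

\begin{proof}
Let $p/q=p_k/q_k$ and let $\eta$ be as in \eqref{eta}. Since $q'^{-2}\leq\eta$, Lemma \ref{perturb} gives $X(p/q,2\eta)\leq x_{k+1}+Cq^{-1/4}$. Now apply Lemma \ref{parab}(ii) with $\de=2\eta$, noting that $q\de=2q^{1/4}/q'$.
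\end{proof}

\section{Quantitative transversality}\label{sec:trans}

In this section we fix a compact set $\cK\subset\cG$ and write $f=P_{p/q,a}$ with $a\in\cK$, and $A=A_{p/q}$. We keep the notation $R$, $E_L$, $N_L$, $y(L)$ of \S\ref{escape} for this map $f$.

\begin{theorem}\label{trans}
If $q\geq C$ and $0\leq L<q$, then
$$
y(L)\leq\frac1q\log\|\nabla A(a)\|+C\,\frac{L+\log q}{q}.
$$
\end{theorem}

We will represent $\nabla A$ by the failure of a quadratic differential to be invariant under push-forward. Mass that escapes to infinity has to be accounted for by this failure, which therefore cannot be too small. The qualitative form of this argument is due to Epstein \cite{E}; see also \cite{BEE} for degenerate parabolic quadratic rational maps. We identify a quadratic differential $Q(z)\,dz^2$ with its coefficient and write $\int_Y|Q|$ for the area integral. The push-forward is
$$
f_*Q(z):=\sum_{f(x)=z}\frac{Q(x)}{f'(x)^2},\qquad\text{so}\qquad\int_Y|f_*Q|\leq\int_{f^{-1}(Y)}|Q|.
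$$

\subsection{An almost invariant quadratic differential}

Apply the construction \eqref{average}, \eqref{average2} to the linear $(1/q)$-chart of \eqref{linear} and return to the variable $z$. With $\rho:=c_0/(\e q)$, we obtain holomorphic functions $\kappa$ and $u_q$ in $\DD_\rho$, bounded by $1$ and vanishing at $0$, such that $\chi(z)=z\,\e^{\kappa(z)}$ satisfies
\begin{equation}\label{chi}
\chi\circ f=\la\chi\,\e^{u_q/q},\qquad u_q(z)=A(a)\,z^q+O(z^{q+1}).
\end{equation}
Moreover, $\DD_\rho\subset E_q$. Let
$$
\Omega:=\frac{\chi'^2}{\chi^{q+2}}=\frac{(1+z\kappa')^2\,\e^{-q\kappa}}{z^{q+2}},
$$
and let $Q(z)=z^{-q-2}+\cdots$ be the sum of the terms of degree $\leq-3$ in the Laurent series of $\Omega$. Since $\la^q=1$, \eqref{chi} gives $f^*\Omega=(1+O(z^q))\,\Omega$. Hence
\begin{equation}\label{inv}
f^*Q-Q=O(z^{-2})\qquad\text{as }z\to0.
\end{equation}
Let $c_1,\ldots,c_{d-1}$ be the finite critical points of $f$ and $v_i:=f(c_i)$.

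\begin{lemma}\label{defect}
We have
$$
Q-f_*Q=\sum_{i=1}^{d-1}\frac{\alpha_i\,v_i^2}{z^2(z-v_i)},\qquad\text{where}\quad|\alpha_i|\leq\frac Cq\,\|\nabla A(a)\|.
$$
\end{lemma}

\begin{proof}
The function $Q-f_*Q$ is rational. At $v_i$ it has at most a simple pole, with residue $\alpha_i:=-Q(c_i)/f''(c_i)$. By \eqref{inv}, and since $0$ is not a critical value, it has at most a double pole at $0$. There are no other poles. Near infinity $f_*Q=O(|z|^{-2-1/d})$, so $Q-f_*Q=O(z^{-3})$. These properties determine $Q-f_*Q$ and give the formula.

To bound the $\alpha_i$, vary $a$ in some direction and denote the derivatives by a dot. The vector field $\xi:=(\dot f/f')\,\partial/\partial z$ is $O(z^2)$ at $0$. By the chain rule the derivative of $f^{\circ q}$ is $(f^{\circ q})'\sum_{j=0}^{q-1}(f^{\circ j})^*\xi$. Therefore
$$
\sum_{j=0}^{q-1}(f^{\circ j})^*\xi=\big(\dot A\,z^{q+1}+O(z^{q+2})\big)\frac{\partial}{\partial z}.
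$$
Multiply both sides by $Q\,dz^2$ and take residues at $0$. The right side gives $\dot A$. By \eqref{inv} we may replace $Q$ by $(f^{\circ j})^*Q$ in the $j$th term on the left, so each term gives $\res(Q\xi,0)$. Since $Q\dot f/f'=O(z^{-2})$ at infinity, the residue theorem yields
$$
\frac{\dot A}{q}=\res(Q\xi,0)=\sum_{i=1}^{d-1}\alpha_i\,\dot f(c_i).
$$
The $c_i$ are distinct and non-zero, so the linear map $\dot a\mapsto(\dot f(c_i))_i$ is invertible. Its inverse is uniformly bounded for $a\in\cK$, and the bound follows.
\end{proof}

\subsection{The flux near the parabolic point}

Assume $q$ is large and set
$$
\sigma:=q^{-3q},\qquad W:=\{z\in\DD_\rho:|\chi(z)|<\sigma\},\qquad S:=W\sm f^{-1}(W).
$$
By Lemma \ref{change}(i), $\chi$ is univalent on $W$. Also $\DD_{\sigma/\e}\subset W\subset\DD_{\e\sigma}$.

\begin{lemma}\label{flux}
If $q\geq C$, then $\int_S|Q|\leq C\,(\|\nabla A(a)\|+q^{-q})$.
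\end{lemma}

\begin{proof}
In the disk $|z|\leq\rho/(4q)$ we have $q|\kappa|\leq1/4$ and $|z\kappa'|\leq1/3$, so $1/3\leq|z^{q+2}\Omega|\leq3$. By Cauchy's estimates, the partial sums of the Taylor series of $z^{q+2}\Omega$ are bounded by $6$ in the disk of half that radius. In particular, $|Q|\leq18\,|\Omega|$ in $W$.

By the Schwarz lemma, $|u_q(z)/z^q-A(a)|\leq2\rho^{-q-1}|z|$. For $z\in W$ and large $q$ the right side is at most $q^{-q}$, and $|z|^q\leq2\sigma^q$. Hence
$$
|u_q|\leq\tau:=\min\{1,\ 2\sigma^q(|A(a)|+q^{-q})\}\qquad\text{in }W.
$$
By \eqref{chi}, $\sigma\e^{-\tau/q}\leq|\chi|<\sigma$ on $S$. It follows that
$$
\int_S|\Omega|\leq2\pi\int_{\sigma\e^{-\tau/q}}^{\sigma}\frac{dt}{t^{q+1}}=\frac{2\pi(\e^\tau-1)}{q\,\sigma^q}\leq C\,(|A(a)|+q^{-q}).
$$
Finally, a linear change of the variable $z$ shows that
\begin{equation}\label{homog}
A(ta_2,t^2a_3,\ldots,t^{d-1}a_d)=t^qA(a).
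\end{equation}
Differentiating at $t=1$ gives $|A(a)|\leq C\,\|\nabla A(a)\|$.
\end{proof}

\subsection{Proof of Theorem \ref{trans}}

We estimate the mass of $Q$ on $E_L\sm E_{L+1}$ in two ways. Since $L<q$, we have $W\subset E_{L+1}$. The set $Y:=E_L\sm W$ satisfies $f^{-1}(Y)\subset(E_{L+1}\sm W)\cup S$, so
$$
\int_Y|Q|\leq\int_Y|f_*Q|+\int_Y|Q-f_*Q|\leq\int_{E_{L+1}\sm W}|Q|+\int_S|Q|+\int_Y|Q-f_*Q|.
$$
All these integrals are finite. As $Y\subset\DD_R\sm\DD_{\sigma/\e}$, Lemma \ref{defect} bounds the last one by $Cq^{-1}\|\nabla A(a)\|\log(1/\sigma)$. Together with Lemma \ref{flux}, this gives
\begin{equation}\label{upper}
\int_{E_L\sm E_{L+1}}|Q|\leq C\,\big(\|\nabla A(a)\|\log q+q^{-q}\big).
\end{equation}

For a lower bound, let $\varphi:=\psi_L^{-1}:N_L\to\DD$. For all but finitely many $t\in\,]R/2,R[$, the component of $\{|f^{\circ L}|<t\}$ containing $0$ is bounded by a smooth Jordan curve $\Gamma_t\subset N_L\sm E_{L+1}$. The function $z\,\varphi(z)^qQ(z)$ has a single pole in $N_L$, at $0$, with residue $\varphi'(0)^q=\e^{qy(L)}$. Hence
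$$
2\pi\,\e^{qy(L)}\leq R\int_{\Gamma_t}|Q|\,|dz|.
$$
Let $M\geq1$ be a bound for $|f'|$ on $\DD_R$, valid for all $a\in\cK$. Then $|(f^{\circ L})'|\leq M^L$ on $E_L$. Integrating over $t$ and using the coarea formula and \eqref{upper}, we obtain
$$
\pi\,\e^{qy(L)}\leq M^L\int_{E_L\sm E_{L+1}}|Q|\leq CM^L\big(\|\nabla A(a)\|\log q+q^{-q}\big).
$$
For large $q$ we have $CM^qq^{-q}\leq R^{-q}\leq\e^{qy(L)}$, so the last term can be absorbed into the left side. Taking logarithms completes the proof. \qed

\section{Continuity and proofs of Theorems \ref{B} and \ref{C}}\label{sec:cont}

\subsection{The gradient at a convergent}

Theorem \ref{trans} is useful only for times $L$ much smaller than $q$, and at such times Lemma \ref{esc} gives a chart whose error is larger than $1/q$. Theorem \ref{A} allows us to improve this chart at almost no cost. For an irrational $\theta$, let
$$
j(k):=\max\{j:q_j^2\leq q_k\}\qquad\text{and}\qquad m_k:=q_{j(k)}.
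$$
The sequence $m_k$ is non-decreasing and tends to infinity, and $j(k)<k$ as soon as $m_k>1$.

\begin{lemma}\label{grad}
Let $\cK\subset\cG$ be compact, $a\in\cK$ and $\theta\in\cB$. If $m_k\geq C$, then
$$
x_k(a)\leq\frac1{q_k}\log\|\nabla A_{p_k/q_k}(a)\|+Cm_k^{-1/4}.
$$
Consequently, there is an $a'$ with $\|a'-a\|\leq1/q_k$ such that
\begin{equation}\label{fullloss}
x_{k+1}(a')\geq x_k(a)+\beta_k-Cm_k^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Write $p/q=p_k/q_k$, $j=j(k)$ and $m=m_k$. Let $L$ be the largest power of $2$ not exceeding $qm^{-1/4}$, and set $\de:=m^{1/2}/q\leq m^{-3/2}$. Let $y$ refer to the map $P_{p/q,a}$. By Lemma \ref{esc}, $X(p/q,\de)\leq y(L)+Cm^{-1/4}$. Since $|\theta-p/q|\leq q^{-2}$, Lemma \ref{perturb} then gives
$$
X(\theta,2\de)\leq y(L)+Cm^{-1/4}.
$$
Apply Theorem \ref{A} to the convergent $p_j/q_j$ and the error $2\de$. As $2\de q_{j+1}\leq2m^{1/2}$, we obtain $x_{j+1}\leq y(L)+Cm^{-1/4}$. For $j<i<k$ we have $q_{i+1}\leq q<q_i^2$, so $\beta_i\leq Cq_i^{-1/4}$. Summing \eqref{step} over these $i$ yields
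$$
x_k\leq y(L)+Cm^{-1/4}.
$$
The first claim now follows from Theorem \ref{trans}. By Cauchy's estimate there is an $a'$ with $\|a'-a\|\leq1/q$ and $|A_{p/q}(a')|\geq\|\nabla A_{p/q}(a)\|/q$. Applying Lemma \ref{loss} at $a'$ gives \eqref{fullloss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Write $A_k=A_{p_k/q_k}$ and fix a compact set $\cK\subset\cG$. By \eqref{sandwich}, $x_k\to-\log r_\theta$ uniformly on $\cK$. Hence Lemma \ref{grad} gives $q_k^{-1}\log\|\nabla A_k\|\geq-\log r_\theta-o(1)$ uniformly on $\cK$. By Lemma \ref{loss}, $q_k^{-1}\log|A_k|\leq-\log r_\theta+Cq_k^{-1/4}$ everywhere. Cauchy's estimate on balls of radius $1/q_k$ and the continuity of $r_\theta$ give the matching upper bound for the gradient.

By \eqref{homog}, $A_k$ has degree at most $q_k$ in each variable. Expanding its logarithmic derivatives in partial fractions and using Fubini's theorem, we see that $\int_\cK\|\nabla A_k\|/|A_k|\leq Cq_k$. Thus the subset of $\cK$ where $\|\nabla A_k\|>q_k^2|A_k|$ has volume at most $C/q_k$. The second assertion follows from the Borel--Cantelli lemma.
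\end{proof}

\subsection{Comparing nearby rotation numbers}

By Lemma \ref{limit}, no polynomial loses more than the tail of the Brjuno sum after the $k$th convergent, up to a small error. By iterating \eqref{fullloss} we can find a nearby polynomial which loses all of it. This leads to the following comparison, in which the two tails are unrelated and may be arbitrarily large.

\begin{lemma}\label{compare}
Let $\cK\subset\cG$ be compact. Suppose $\theta,\theta'\in\cB$ have the same convergents up to index $k$, and $m_k\geq C$. Then for every $a\in\cK$ there is an $a'$ such that
$$
\|a'-a\|\leq4/q_k\qquad\text{and}\qquad U_\theta(a)\leq U_{\theta'}(a')+Cm_k^{-1/4}.
$$
\end{lemma}

\begin{proof}
The numbers $q_k$, $m_k$ and $B_k$ are the same for $\theta$ and $\theta'$, and $|\theta-\theta'|\leq q_k^{-2}$. By Lemma \ref{perturb}, $X_a(\theta,2q_k^{-3/2})\leq x_k(\theta',a)+Cq_k^{-1/2}$. Applying Theorem \ref{A} to $\theta$, and then \eqref{sandwich} at the index $k+1$, we get
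\begin{equation}\label{half}
U_\theta(a)\leq x_k(\theta',a)-B_k+Cq_k^{-1/4}.
\end{equation}

From here on all quantities refer to $\theta'$. Call an index $i\geq k$ {\bit long} if $q_{i+1}\geq q_i^2$. If $i<i'$ are long, then $j(i)<i\leq j(i')$. Hence the $j(i)$ for long $i$ are distinct and at least $j(k)$, so
$$
\sum_{i\text{ long}}m_i^{-1/4}\leq Cm_k^{-1/4}.
$$
Fix a compact neighborhood $\cK'\subset\cG$ of $\cK$. Starting with $a^{(k)}:=a$, define $a^{(i+1)}$ as follows. If $i$ is long, it is the parameter given by \eqref{fullloss} at $a^{(i)}$, with the constants of $\cK'$. Otherwise $a^{(i+1)}:=a^{(i)}$; in this case $\beta_i\leq Cq_i^{-1/4}$ and $x_{i+1}\geq x_i$. The total displacement is at most $4/q_k$, so the sequence stays in $\cK'$ when $m_k$ is large. Adding up the inequalities, we obtain for all $n\geq k$
$$
x_n(a^{(n)})-B_n\geq x_k(a)-B_k-Cm_k^{-1/4}.
$$
Choose $n$ so large that $B(\theta')-B_n\leq m_k^{-1/4}$ and set $a':=a^{(n)}$. The left inequality in \eqref{sandwich} gives $U_{\theta'}(a')\geq x_k(\theta',a)-B_k-Cm_k^{-1/4}$, and the result follows from \eqref{half}.
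\end{proof}

\subsection{Proof of Theorem \ref{B}}

We will use three known facts.
\begin{enumerate}
\item[(a)] There is a constant $C$ such that $\log r_\theta(a^\circ)+B(\theta)\leq C$ for all $\theta\in\cB$ \cite{BC1}. In other words, $U_\theta(a^\circ)\geq-C$.

\item[(b)] In an analytic family of quadratic-like maps with a Siegel fixed point of constant multiplier, the logarithm of the conformal radius of the Siegel disk is harmonic in the parameter. Indeed, the Julia set moves holomorphically, and harmonicity follows from an observation of D.~Sullivan (see \cite{BC3} and \cite{BP}).

\item[(c)] Suppose a sequence of plurisubharmonic functions in a domain is locally uniformly bounded above and does not tend to $-\infty$ locally uniformly. Then a subsequence $U_n$ converges in $\Lloc$ and almost everywhere to a plurisubharmonic function $U$, and $\limsup U_n(a_n)\leq U(a)$ whenever $a_n\to a$ (Hartogs's lemma; see \cite[\S3.2]{H}).
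\end{enumerate}
For $a$ in a neighborhood of $a^\circ$ independent of $\theta$, the map $P_{\theta,a}$ has a quadratic-like restriction onto $\DD_{10}$ with the same Siegel disk. By (b), all the $U_\theta$ are pluriharmonic in this neighborhood, so their convergence in $\Lloc$ implies convergence at $a^\circ$. By (a), (c) and Lemma \ref{limit}, the family $\{U_\theta\}_{\theta\in\cB}$ is relatively compact in $\Lloc$. Note that $V_\theta=U_\theta-U_\theta(a^\circ)$.

Since $\cB$ is dense in $\RR$, it suffices to show that $V_\theta$ has a limit as $\theta\in\cB$ tends to any given $\theta_*\in\RR$ (the value $\theta=\theta_*$ being allowed if $\theta_*\in\cB$), and that this limit is $V_{p/q}$ when $\theta_*=p/q$.

\medskip
$\bullet$ {\bf Case 1.} $\theta_*$ is irrational. Take two sequences $\theta_n,\theta'_n\to\theta_*$ in $\cB$ such that $U_{\theta_n}\to U$ and $U_{\theta'_n}\to U'$ as in (c). For each $k$, the numbers $\theta_n$ and $\theta'_n$ eventually share the convergents of $\theta_*$ up to index $k$. By Lemma \ref{compare}, for every $a\in\cG$ there is a sequence $a_n\to a$ with
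$$
U_{\theta_n}(a)\leq U_{\theta'_n}(a_n)+o(1).
$$
By (c), $U\leq U'$ almost everywhere. By symmetry, $U=U'$. Thus $U_\theta$ converges as $\theta\to\theta_*$, and so does $V_\theta$.

\medskip
$\bullet$ {\bf Case 2.} $\theta_*=p/q$. Write $A=A_{p/q}$ and take a sequence $\theta_n\to p/q$ in $\cB$ such that $U_{\theta_n}\to U$ as in (c). For large $n$ the fraction $p/q$ is a convergent of $\theta_n$, say of index $k$, and the next denominator $q'$ tends to infinity with $n$. Hence the number $\eta$ in \eqref{eta} tends to $0$. Fix $a$ with $A(a)\neq0$. For large $n$, Lemmas \ref{cross}, \ref{perturb} and \ref{parab}(iii) give
$$
x_{k+1}(\theta_n,a)\leq X_a(p/q,\eta)+C\leq\frac1q\log|A(a)|+\beta_k+C.
$$
Since $B_{k+1}\geq\beta_k$, it follows from \eqref{sandwich} that $U_{\theta_n}(a)\leq\frac1q\log|A(a)|+C$. How large $n$ must be depends on $a$, but the constant $C$ is absolute. Thus the plurisubharmonic function $U-\frac1q\log|A|$ on $\{A\neq0\}$ is at most $C$ almost everywhere, hence everywhere. It extends across the hypersurface $\{A=0\}$ to a plurisubharmonic function on $\CC^{d-1}$ which is bounded above, so it is constant. As $U_{\theta_n}(a^\circ)\to U(a^\circ)$, we conclude that $V_{\theta_n}\to U-U(a^\circ)=V_{p/q}$.

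\medskip
This proves the main assertion. Part (i) follows from the identity $\Phi(\theta)+\log r_\theta=\Upsilon(\theta)-V_\theta$ on $\cB$ and the continuity of $\Upsilon$ \cite{BC2}. Part (ii) follows by applying $dd^c$. \qed

\subsection{Proof of Corollary \ref{cubic}}

The family in the corollary is $P_{\theta,a(c)}$, where
$$
a(c)=(a_2(c),a_3(c))=\Big(-\frac{1+1/c}{2},\ \frac1{3c}\Big).
$$
For $t\in\CC^*$ the relation $V_\theta(ta_2,t^2a_3)=V_\theta(a_2,a_3)+\log|t|$ holds for rational $\theta$ by \eqref{homog}. By Theorem \ref{B} it holds for every real $\theta$, at first almost everywhere, and then everywhere since both sides are plurisubharmonic. The map $(t,c)\mapsto(ta_2(c),t^2a_3(c))$ has Jacobian $t^2(c-1)/(6c^3)$, so it is locally biholomorphic where $t\neq0$ and $c\neq1$. It follows from Theorem \ref{B} that the subharmonic functions $c\mapsto V_\theta(a(c))$ depend continuously on $\theta$ in $\Lloc(\CC^*\sm\{1\})$. They are locally uniformly bounded above in $\CC^*$, so by (c) they also depend continuously on $\theta$ in $\Lloc(\CC^*)$. Their Laplacians are the required measures $\mu_\theta$. \qed

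\begin{thebibliography}{AAAA}

\bibitem[\bf BC1]{BC1} X.~Buff and A.~Ch\'eritat, {\it Upper bound for the size of quadratic Siegel disks}, Invent. Math. {\bf 156} (2004) 1--24.

\bibitem[\bf BC2]{BC2} X.~Buff and A.~Ch\'eritat, {\it The Brjuno function continuously estimates the size of quadratic Siegel disks}, Ann. of Math. {\bf 164} (2006) 265--312.

\bibitem[\bf BC3]{BC3} X.~Buff and A.~Ch\'eritat, {\it A new proof of a conjecture of Yoccoz}, Ann. Inst. Fourier {\bf 61} (2011) 319--350.

\bibitem[\bf BCR]{BCR} X.~Buff, A.~Ch\'eritat, and P.~Roesch, {\it Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.

\bibitem[\bf BEE]{BEE} X.~Buff, J.~\'Ecalle, and A.~Epstein, {\it Limits of degenerate parabolic quadratic rational maps}, Geom. Funct. Anal. {\bf 23} (2013) 42--95.

\bibitem[\bf BP]{BP} X.~Buff and C.~L.~Petersen, {\it On the size of linearization domains}, Math. Proc. Cambridge Philos. Soc. {\bf 145} (2008) 443--456.

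\bibitem[\bf C1]{C1} A.~Ch\'eritat, {\it Sur l'implosion parabolique, la taille des disques de Siegel \& une conjecture de Marmi, Moussa et Yoccoz}, Habilitation thesis, 2008.

\bibitem[\bf C2]{C2} A.~Ch\'eritat, {\it On the size of Siegel disks with fixed multiplier for cubic polynomials}, arXiv:2003.13337.

\bibitem[\bf DLZ]{DLZ} D.~Dudko, Y.~Luo, and R.~Zhang, {\it Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[\bf D]{D} P.~Duren, {\it Univalent Functions}, Springer, 1983.

\bibitem[\bf E]{E} A.~Epstein, {\it Infinitesimal Thurston rigidity and the Fatou-Shishikura inequality}, Stony Brook IMS preprint 1999/1, arXiv:math/9902158.

\bibitem[\bf H]{H} L.~H\"ormander, {\it Notions of Convexity}, Birkh\"auser, 1994.

\bibitem[\bf M]{M} J.~Milnor, {\it Dynamics in One Complex Variable}, 3rd ed., Annals of Mathematics Studies {\bf 160}, Princeton University Press, 2006.

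\bibitem[\bf PZ]{PZ} C.~L.~Petersen and S.~Zakeri, {\it Buff forms and invariant curves of near-parabolic maps}, arXiv:2412.17125.

\bibitem[\bf Y]{Y} J.-C.~Yoccoz, {\it Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque {\bf 231} (1995) 3--88.

\bibitem[\bf Z]{Z} S.~Zakeri, {\it Dynamics of cubic Siegel polynomials}, Comm. Math. Phys. {\bf 206} (1999) 185--233.

\end{thebibliography}

\end{document}
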